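\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.9cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}{Assumption}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\allowdisplaybreaks

\begin{document}

\title[Equivalence of ensembles for the discrete NLS]{Equivalence of ensembles and absence of phase coexistence for the discrete nonlinear Schr\"odinger equation}
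\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the thermodynamic limit of the microcanonical ensemble of the discrete nonlinear Schr\"odinger equation, with its full Hamiltonian, in every dimension, for every power nonlinearity, and at every admissible mass and energy density. Below the infinite temperature line, the limit is the unique translation and phase invariant Gibbs state at a uniquely determined temperature and chemical potential. Above this line, the limit is Gaussian and the excess energy localizes. The main step is to show that a complex lattice field with a strictly convex potential in $|u|^2$ has no phase coexistence apart from the rotation of the phase. In dimensions $d\geq 3$, it follows that the condensate density is continuous. The proof compares the weights of the same random walk in two hypothetical coexisting phases.
\end{abstract}

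\subjclass[2020]{82B05, 82B20, 82B26, 60F10, 60K35, 35Q55}
\keywords{Microcanonical ensemble, equivalence of ensembles, discrete nonlinear Schr\"odinger equation, Gibbs state, phase transition, random walk representation}

\maketitle

\section{Introduction}

\subsection{Motivation}
Let $\T_L=(\Z/L\Z)^d$ and $N=L^d$. For $p>1$, the \emph{discrete nonlinear Schr\"odinger equation} (DNLS)
\begin{align}\label{dnls}
i\partial_t u=-\Delta u+|u|^{p-1}u,\qquad u:\T_L\to\C,
\end{align}
preserves the Lebesgue measure, as well as the mass and the energy
\begin{align}\label{MH}
M(u)=\sum_x|u_x|^2,\qquad H(u)=\sum_{xy}|u_x-u_y|^2+\frac1q\sum_x|u_x|^{2q},\qquad q:=\frac{p+1}{2}.
\end{align}
Here $xy$ runs over the unoriented nearest neighbor edges. Hence the uniform distribution $\PP^\delta_L$ on
\begin{align}\label{shell}
C^\delta_L:=\big\{u\in\C^{\T_L}\ \big|\ |M(u)/N-a|\leq\delta,\ |H(u)/N-E|\leq\delta\big\}
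\end{align}
is invariant under the flow. This is the \emph{microcanonical ensemble}. Its limit as $L\to\infty$ and then $\delta\to0$ describes a typical solution with mass density $a$ and energy density $E$. The sign of the nonlinearity plays no role in this question (see Remark \ref{focusing}).

The statistical mechanics of the NLS goes back to Lebowitz, Rose and Speer \cite{lrs}. Chatterjee \cite{cha1} showed that when the total mass and energy stay bounded, the microcanonical ensemble of the mass-subcritical focusing equation concentrates on a soliton. When they are proportional to the volume, as in \eqref{shell}, Rasmussen, Cretegny, Kevrekidis and Gr\o nbech-Jensen \cite{rckg} proposed a phase diagram with a thermal region and a localized region, separated by a line of infinite temperature (see also \cite{jr,ru}).

Without the gradient term in $H$, this picture is well understood. Chatterjee \cite{cha2} treated the cubic case. Nam \cite{nam}, motivated by the DNLS, developed a general theory for several unbounded one-site constraints, covering both the equivalence of ensembles and localization. In these models the limits are product measures, and they are unique because the entropy of a one-site distribution is strictly concave.

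The gradient term changes the nature of the problem. The entropy per site is an affine function of a stationary field, so it may have several maximizers. For $d\geq3$ it does: the phase symmetry is broken at low energy \cite{fss}, which is the classical form of Bose--Einstein condensation. One has to decide whether there is any further coexistence. If, for example, a dense and a dilute phase coexisted, there would be values of $(a,E)$ that no homogeneous phase realizes. We prove that no further coexistence occurs.

\subsection{Previous works and our contributions}
The general theory of the equivalence of ensembles \cite{dsz,g95,lps} identifies the limit points of microcanonical ensembles as Gibbs states. To deduce convergence, one needs a uniqueness theorem at the parameters in question. For the DNLS, the neighborhood of the infinite temperature line was analyzed in \cite{gilm} with the hopping term neglected. The infinite temperature phase of the quantum analogue was treated in \cite{ht}.

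Translation invariant Gibbs states have been classified at all temperatures for the Ising model \cite{ads,bo,ra} and for the real $\varphi^4$ model \cite{gpps}. The latter proof starts from the Griffiths--Simon approximation of the quartic potential by Ising spins. For the plane rotator, the classical results \cite{bfl,mmp,fp} give the classification at those temperatures where the free energy is differentiable, which leaves a countable exceptional set. A conditional result on the continuity of its magnetization is in \cite{zg}. When the amplitude $|u_x|$ can vary, there is an additional difficulty, since the mass density itself may jump. Such jumps do occur in diluted $O(n)$ models \cite{csz}.

Our main contribution is to show that convexity of the potential as a function of $|u|^2$ excludes these jumps, and to deduce the classification of translation invariant Gibbs states at all temperatures (Theorem \ref{thm gibbs}). Neither a Lee--Yang property nor an approximation by spins of fixed length is used, so all powers $p>1$ are covered. This yields the limit of \eqref{shell} at all admissible $(a,E)$ (Theorems \ref{thm main} and \ref{thm loc}), and the continuity of the condensation transition (Theorem \ref{thm cont}). We are not aware of an earlier proof that \eqref{shell} converges throughout the thermal region in $d\geq3$, even for $p=3$.

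The idea is as follows. Suppose that a dense and a dilute phase coexist. The representation of Brydges, Fr\"ohlich and Spencer \cite{bfs} writes the mass density as the total weight of the random walks through the origin. By convexity, each walk weighs less in the dense phase. The extra mass must therefore be carried by very long walks. We show that these walks are too sparse to disturb the dense phase around them. Consequently, they lose a fixed factor per unit time in comparison with the dilute phase. In the dilute phase, the total weight of long walks grows subexponentially. So in the dense phase they carry no mass, which is a contradiction. One may view this as a use of the principle that a condensed phase has no gap \cite{hp}.

Several ingredients are classical. Convexity in $|u|^2$ was combined with the random walk representation in \cite{bfs,bfso} to prove Gaussian-type inequalities. The correlation inequalities we use, and the passage from nearest neighbor correlations to all phase invariant ones, are due to Ginibre \cite{gi} and to Messager, Miracle-Sol\'e and Pfister \cite{mmp}. Lemma \ref{lem prop} plays a role similar to that of the local comparison of influences in \cite{ag}. The new step is Proposition \ref{prop key}.

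\subsection{Organization of the paper}
Section \ref{sec results} contains the statements. Section \ref{sec tools} provides the comparison lemmas and the random walk representation. We rule out phase coexistence in Section \ref{sec coex}, and return to the microcanonical ensemble in Section \ref{sec micro}. Section \ref{sec ex} gives examples. Two standard thermodynamic lemmas are proved in the appendix.

We write $u_x=r_xe^{i\theta_x}$ and $s_x=r_x^2$. A measure or function is \emph{phase invariant} if it is invariant under $u\mapsto e^{i\theta}u$ for all $\theta\in\R$. The shifts are denoted by $\tau_x$, and the relative entropy by $\Ent(\cdot|\cdot)$. We set $B_K=[-K,K]^d\cap\Z^d$ and $[v]_K=|B_K|^{-1}\sum_{x\in B_K}v_x$. Fields on $\T_L$ are extended periodically to $\Z^d$. Convergence of measures is tested against bounded continuous local functions.

\section{Main results}\label{sec results}
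We work with the following class of potentials.

\begin{assumption}\label{ass}
The function $V:[0,\infty)\to\R$ satisfies\\
(C1) $V$ is $C^1$ and strictly convex,\\
(C2) $V(s)/s\to\infty$ as $s\to\infty$,\\
(C3) $V'$ grows at most polynomially.
\end{assumption}

\begin{definition}
Let $\beta>0$. A \emph{Gibbs state} for $(\beta,V)$ is a translation invariant probability measure $\nu$ on $\C^{\Z^d}$ with $\nu(s_0)<\infty$ such that, for every finite $\Lambda$, the conditional density of $(u_x)_{x\in\Lambda}$ given the other coordinates is proportional to
\begin{align*}
\exp\Big(\beta\sum_{xy:\ \{x,y\}\cap\Lambda\neq\emptyset}(u_x\bar u_y+\bar u_xu_y)-\sum_{x\in\Lambda}V(s_x)\Big).
\end{align*}
\end{definition}

Note that translation invariance is part of the definition. The grand canonical weight $e^{-\beta H+\mu M}$ of the DNLS corresponds to
\begin{align}\label{Vdnls}
V(s)=\frac{\beta}{q}s^q+(2d\beta-\mu)s,
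\end{align}
which satisfies Assumption \ref{ass} for all $p>1$, $\beta>0$ and $\mu\in\R$. In this case we speak of Gibbs states for $(\beta,\mu)$. Define
\begin{align*}
g_1(a):=\frac{a^q}{q},\qquad g_2(a):=2da+\Gamma(q)a^q.
\end{align*}
The first is the minimal energy density at mass density $a$. The second is the energy density of the measure $\gamma_a$ under which the $u_x$ are independent with density $(\pi a)^{-1}e^{-|u|^2/a}$. We call $(a,E)$ \emph{admissible} if $a>0$ and $E>g_1(a)$.

\begin{theorem}\label{thm main}
Let $d\geq1$ and $p>1$, and let $(a,E)$ be admissible. There is a probability measure $\nu^*$ on $\C^{\Z^d}$ such that, for every bounded continuous local function $F$,
\begin{align}\label{conv}
\lim_{\delta\to0}\limsup_{L\to\infty}\big|\PP^\delta_L(F)-\nu^*(F)\big|=0.
\end{align}
If $F$ is also phase invariant, then for every $\epsilon>0$,
\begin{align}\label{conc}
\limsup_{\delta\to0}\limsup_{L\to\infty}\frac1N\log\PP^\delta_L\Big(\Big|\frac1N\sum_{x\in\T_L}F(\tau_xu)-\nu^*(F)\Big|>\epsilon\Big)<0.
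\end{align}
The measure $\nu^*$ is as follows.\\
(i) If $E<g_2(a)$, then $\nu^*$ is the unique phase invariant Gibbs state for a uniquely determined pair $(\beta,\mu)$. Its mass and energy densities are $a$ and $E$. The map $(a,E)\mapsto(\beta,\mu)$ is a homeomorphism from $\{a>0,\ g_1(a)<E<g_2(a)\}$ onto $(0,\infty)\times\R$.\\
(ii) If $E\geq g_2(a)$, then $\nu^*=\gamma_a$.
\end{theorem}

In case (ii), the energy $E-g_2(a)$ is missing from the limit. It is carried by sites of diverging amplitude. To state this, let $X_R:=(qN)^{-1}\sum_x(|u_x|^{2q}-R)_+$.

\begin{theorem}\label{thm loc}
Let $(a,E)$ be admissible and $\epsilon>0$. For all sufficiently large $R$,
\begin{align}\label{loc}
\limsup_{\delta\to0}\limsup_{L\to\infty}\frac1N\log\PP^\delta_L\big(|X_R-(E-g_2(a))_+|>\epsilon\big)<0.
\end{align}
In particular, if $E\leq g_2(a)$, the same bound holds for the event $\{\max_x|u_x|^{2q}>\epsilon N\}$.
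\end{theorem}

We do not address the number of sites that carry the excess energy. The difficult part of these theorems is the region $E<g_2(a)$, where they rest on the following result.

\begin{theorem}\label{thm gibbs}
Let $d\geq1$ and $\beta>0$, and let $V$ satisfy Assumption \ref{ass}. Then there is exactly one phase invariant Gibbs state. Moreover, with $m:=\sup|\nu(u_0)|$, the supremum being over all Gibbs states, the following holds.\\
(i) If $m=0$, there is only one Gibbs state.\\
(ii) If $m>0$, the ergodic Gibbs states are the phase rotations $\nu^\theta$, $\theta\in\R/2\pi\Z$, of a single state, and $\nu^\theta(u_0)=me^{i\theta}$.
\end{theorem}

The number $m^2$ is the \emph{condensate density}. For the DNLS in $d\geq3$, both alternatives occur (see Section \ref{sec ex}), and the transition between them is continuous.

\begin{theorem}\label{thm cont}
Let $d\geq3$ and $p>1$. The condensate density of the DNLS is a continuous function of $(\beta,\mu)\in(0,\infty)\times\R$, and hence of $(a,E)$ in the region $g_1(a)<E<g_2(a)$.
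\end{theorem}

\begin{remark}\label{focusing}
For even $L$, the substitution $u_x\mapsto(-1)^{x_1+\cdots+x_d}u_x$ turns the focusing Hamiltonian, in which the last term of $H$ has the opposite sign, into $4dM-H$. The focusing constraint set with densities $(a,4da-E)$ becomes a translation and phase invariant set lying between $C_L^{\delta/(4d+1)}$ and $C_L^{(4d+1)\delta}$. The proofs in Section \ref{sec micro} apply to such a set without change.
\end{remark}

\begin{remark}
Since $\PP^\delta_L$ is invariant under \eqref{dnls}, Birkhoff's theorem and Markov's inequality turn \eqref{conc} into a statement about solutions. Outside an exponentially small fraction of initial data, the spatial average of $F$ stays within $\epsilon$ of $\nu^*(F)$, except on a set of times of exponentially small density. No ergodicity of the flow is needed.
\end{remark}

\section{Comparison of systems and the random walk representation}\label{sec tools}
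Fix $\beta>0$. A \emph{system} consists of a cube or a torus $\Lambda$, potentials $(V_x)_{x\in\Lambda}$ satisfying Assumption \ref{ass}, and fields $h_x\in\C$. We write $\av{\cdot}$ for the expectation under the probability density proportional to
\begin{align}\label{system}
\exp\Big(\beta\sum_{xy}(u_x\bar u_y+\bar u_xu_y)+\sum_x(\bar h_xu_x+h_x\bar u_x)-\sum_xV_x(s_x)\Big).
\end{align}
For $k\in\Z^\Lambda$, let $\chi_r(k)$ be the conditional expectation of $e^{ik\cdot\theta}$ given the amplitudes $r$. We call $k$ \emph{neutral} if $\sum_xk_x=0$. We write $\mathbf 1_x$ for the unit vector at $x$, and $k_{xy}:=\mathbf 1_x-\mathbf 1_y$.

A system \emph{dominates} a second system on the same graph, whose data we mark with tildes, if for every $x$ the field $h_x$ is real, $h_x\geq|\tilde h_x|$, and $\tilde V_x-V_x$ is non-decreasing.

\subsection{Preliminaries: correlation inequalities}
The first lemma is a form of the inequalities of \cite{gi,mmp}. We include the proof.

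\begin{lemma}\label{lem gin}
Let $\chi(k)$ and $\tilde\chi(k)$ be the expectations of $e^{ik\cdot\theta}$ under the densities on $(\R/2\pi\Z)^\Lambda$ proportional to
\[
\exp\Big(\sum_AJ_A\cos(A\cdot\theta)\Big)\quad\text{and}\quad\exp\Big(\sum_A\tilde J_A\cos(A\cdot\theta-\varphi_A)\Big),
\]
where $A$ runs over a finite subset of $\Z^\Lambda$ and $0\leq\tilde J_A\leq J_A$. Then for all $k,l\in\Z^\Lambda$,
\begin{gather}
|\tilde\chi(k)|\leq\chi(k),\label{gin1}\\
|\chi(k+l)\tilde\chi(k)-\chi(k)\tilde\chi(k+l)|^2\leq2\big(\chi(l)-\re\tilde\chi(l)\big),\label{gin2}\\
\chi(k+l)^2\chi(k)^2\leq\chi(l).\label{gin3}
\end{gather}
\end{lemma}

\begin{proof}
In the product of the two measures, substitute $\theta=\alpha-\alpha'$ and $\tilde\theta=\alpha+\alpha'$. This map preserves the Haar measure. With $b=A\cdot\alpha-\varphi_A/2$ and $b'=A\cdot\alpha'-\varphi_A/2$,
\[
J_A\cos(A\cdot\theta)+\tilde J_A\cos(A\cdot\tilde\theta-\varphi_A)=(J_A+\tilde J_A)\cos b\cos b'+(J_A-\tilde J_A)\sin b\sin b'.
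\]
Thus the product density is a positive semidefinite kernel in $(\alpha,\alpha')$. In the semi-inner product that it defines, the functions $v_k=e^{ik\cdot\alpha}$ satisfy $(v_{k+l},v_{k-l})=\chi(k)\tilde\chi(l)$. In particular, $\|v_{\pm k}\|^2=\chi(k)\leq1$ and $(v_k,v_{-k})=\tilde\chi(k)$. The Cauchy--Schwarz inequality now gives \eqref{gin1}. Applied to $(v_{2k+l},v_l-v_{-l})$, it gives \eqref{gin2}. Applied to $(v_{2k+l},v_l)$ with two identical measures, it gives \eqref{gin3}.
\end{proof}

If one system dominates another and $r\geq\tilde r$, the lemma applies to $\chi_r$ and $\tilde\chi_{\tilde r}$. It also gives a lower bound. Suppose that the fields are non-negative, and that $k$ is neutral and supported in a finite connected set $B\subset\Lambda$. Then
\begin{align}\label{pos}
\min_{x\in B}r_x\geq\eta>0\quad\Longrightarrow\quad\chi_r(k)\geq c(\beta,\eta,k,B)>0.
\end{align}
Indeed, by \eqref{gin1} we may keep only the edges of $B$, with coupling $2\beta\eta^2$. After expanding the exponential in powers of $e^{\pm i(\theta_x-\theta_y)}$, all terms are non-negative and at least one is positive.

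\begin{lemma}\label{lem holley}
If one system dominates another, their amplitudes can be coupled so that $r\geq\tilde r$.
\end{lemma}

\begin{proof}
The density of $r$ is proportional to $f(r)=Y(r)\prod_xr_xe^{-V_x(r_x^2)}$, where $Y(r)$ is the integral over $\theta$ of the exponential of the first two sums in \eqref{system}. We have
\begin{align}\label{dY}
\partial_{r_x}\log Y(r)=2\beta\sum_{y\sim x}r_y\re\chi_r(k_{xy})+2\re\big(\bar h_x\chi_r(\mathbf 1_x)\big).
\end{align}
By \eqref{gin1}, $\nabla\log Y(r)\geq\nabla\log\tilde Y(\tilde r)$ whenever $r\geq\tilde r$. For arbitrary $r,\tilde r$, integrate this along the parallel segments from $r$ to $r\vee\tilde r$ and from $r\wedge\tilde r$ to $\tilde r$. Since $\tilde V_x-V_x$ is non-decreasing, we obtain
\[
f(r\vee\tilde r)\tilde f(r\wedge\tilde r)\geq f(r)\tilde f(\tilde r).
\]
By the Holley--Preston theorem \cite{pr}, this condition implies stochastic domination. Strassen's theorem \cite{st} provides the coupling.
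\end{proof}

We will also use pairs of systems with random fields. In that case we apply Strassen's theorem to the joint law of the fields and the amplitudes, declaring two points comparable only if their fields agree.

\subsection{Propagation of equality}
The next lemma says that two ordered systems which nearly agree at a site must nearly agree at its neighbors.

\begin{lemma}\label{lem prop}
Let $V$ satisfy Assumption \ref{ass}. Consider a sequence of pairs of possibly random systems, the first dominating the second, coupled so that $r\geq\tilde r$. Let $x$ be a site, and assume that along the sequence\\
(i) $\E s_x$ and $\E s_y$, $y\sim x$, are bounded,\\
(ii) the data at $x$ are deterministic, $h_x\to0$, and, up to additive constants, $V_x(s)=V(s+b)+ts$ and $\tilde V_x(s)=V(s+b)+\tilde ts$, where $b\geq0$ is bounded and $t,\tilde t\to0$,\\
(iii) $r_x-\tilde r_x\to0$ in probability.\\
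Then for each $y\sim x$, in probability,
\[
r_y-\tilde r_y\to0\quad\text{and}\quad\tilde r_y\big(\chi_r(k_{xy})-\re\tilde\chi_{\tilde r}(k_{xy})\big)\to0.
\]
\end{lemma}

\begin{proof}
Set $W=\sum_{y\sim x}r_y\chi_r(k_{xy})$ and $\tilde W=\sum_{y\sim x}\tilde r_y\re\tilde\chi_{\tilde r}(k_{xy})$. Let $0\leq\phi\in C^1_c(0,\infty)$. Integrating by parts in $r_x$ and using \eqref{dY},
\[
2\beta\,\E[\phi(r_x)W]=\E\,\psi_b(r_x)+o(1),\qquad\psi_b(r):=\phi(r)\big(2rV'(r^2+b)-1/r\big)-\phi'(r).
\]
The same identity holds in the second system. The functions $\psi_b$ are uniformly bounded and uniformly equicontinuous, and $\tilde W$ is bounded in $L^2$. Hence (iii) implies $\E[\phi(r_x)(W-\tilde W)]\to0$. In the decomposition
\begin{align}\label{WW}
W-\tilde W=\sum_{y\sim x}(r_y-\tilde r_y)\chi_r(k_{xy})+\sum_{y\sim x}\tilde r_y\big(\chi_r(k_{xy})-\re\tilde\chi_{\tilde r}(k_{xy})\big),
\end{align}
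every term is non-negative by \eqref{gin1}.

The variables $r_x$ are tight in $(0,\infty)$. Indeed, they are bounded in $L^2$, the neighboring spins are tight, and the conditional density of $u_x$ is uniformly bounded when the neighboring spins lie in a bounded set. Since $\phi$ is arbitrary, every term of \eqref{WW} tends to zero in probability. Finally, on the event $\{r_x>\eta,\ r_y-\tilde r_y>\eta\}$, the factor $\chi_r(k_{xy})$ is bounded below by \eqref{pos}. So $r_y-\tilde r_y\to0$ in probability.
\end{proof}

\subsection{Random walk representation}
A \emph{walk} $\omega$ is a nearest neighbor path $(x_0,\dots,x_n)$, $n\geq0$, together with holding times $t_0,\dots,t_n>0$. Its local time is $\ell=\ell^\omega=\sum_it_i\mathbf 1_{x_i}$, and its duration is $T=\sum_x\ell_x$. We write $\int_{x\to y}d\omega$ for the sum over all paths from $x$ to $y$ of the integral against $\beta^ndt_0\cdots dt_n$. We set $\int_{x\to}=\sum_y\int_{x\to y}$. This measure is invariant under reversal. Cutting a walk at a time when it is at $y$ gives, for $f\geq0$,
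\begin{align}\label{cut}
\int_{x\to z}\ell_y\,f(\ell)\,d\omega=\int_{x\to y}\int_{y\to z}f(\ell^\omega+\ell^{\omega'})\,d\omega'\,d\omega.
\end{align}

Consider a system with $h_x\geq0$. For $\ell\in[0,\infty)^\Lambda$, let $\av{\cdot}_\ell$ be the system with potentials $V_x(\cdot+\ell_x)$, and define
\[
w(\ell):=\Big\langle\exp\Big(-\sum_x\big[V_x(s_x+\ell_x)-V_x(s_x)\big]\Big)\Big\rangle.
\]
This is a ratio of partition functions. So $w(\ell+\ell')=w(\ell)w_\ell(\ell')$, where $w_\ell$ is the same quantity for $\av{\cdot}_\ell$. By the convexity of the potentials,
\begin{align}\label{mono}
\av{\cdot}_\ell\ \text{ dominates }\ \av{\cdot}_{\ell'}\quad\text{whenever }\ell\leq\ell'.
\end{align}

\begin{lemma}[\cite{bfs}]\label{lem bfs}
For a polynomial $Q$ in $u,\bar u$ and a bounded continuous function $F$,
\begin{align}\label{bfs}
\av{u_xQF(s)}=\sum_y\int_{x\to y}w(\ell)\Big\langle\Big(h_yQ+\frac{\partial Q}{\partial\bar u_y}\Big)F(s+\ell)\Big\rangle_\ell d\omega.
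\end{align}
\end{lemma}

\begin{proof}
Let $f(s)=F(s)\exp(-\sum_yV_y(s_y))$, and let $\mathcal E(u)$ be the exponential of the first two sums in \eqref{system}. Since $u_xf(s)=-\partial_{\bar u_x}\int_0^\infty f(s+t\mathbf 1_x)dt$, integration by parts gives
\[
\int u_xQf(s)\mathcal E\,du=\int_0^\infty\!\!\int\Big(\beta\sum_{y\sim x}u_yQ+h_xQ+\frac{\partial Q}{\partial\bar u_x}\Big)f(s+t\mathbf 1_x)\mathcal E\,du\,dt.
\]
Iterate on the first term. For every $A$ we have $|f(s)|\leq C_Ae^{-A\sum_ys_y}$. So for large $A$, the remainder after $n$ steps is $O((2d\beta/A)^n)$, which tends to zero.
\end{proof}

Now let the system be on the torus, with constant potential and constant field $h\geq0$. All the measures $\av{\cdot}_\ell$ are invariant under complex conjugation. Taking $Q=1$, $u_y$ and $\bar u_y$ in \eqref{bfs}, we find
\begin{gather}
\av{u_xu_yF(s)}=h^2\int_{x\to}\int_{y\to}w(\ell)\av{F(s+\ell)}_\ell\,d\omega'd\omega,\qquad\ell=\ell^\omega+\ell^{\omega'},\label{uu}\\
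\av{u_x\bar u_yF(s)}=\av{u_xu_yF(s)}+\int_{x\to y}w(\ell)\av{F(s+\ell)}_\ell\,d\omega.\label{uubar}
\end{gather}
These two formulas also hold for each system $\av{\cdot}_{\ell'}$, with $w_{\ell'}$ in place of $w$. By \eqref{uubar},
\begin{align}\label{G}
G(x,y):=\int_{x\to y}w(\ell)\,d\omega=2\av{\im u_x\,\im u_y}.
\end{align}
Define a translation invariant measure $\mathcal N$ on local times, and its version $\Pi$ seen from the origin, by
\begin{align}\label{N}
\int f\,d\mathcal N:=\sum_x\int_{x\to x}\frac{f(\ell)w(\ell)}{T}d\omega+h^2\sum_x\int_{x\to}f(\ell)w(\ell)\,d\omega,\qquad\Pi(d\ell):=\ell_0\,\mathcal N(d\ell).
\end{align}
By \eqref{cut}, $\int_{x\to x}\ell_0f\,d\omega=\int_{0\to0}\ell_xf\,d\omega$ for every $f=f(\ell)\geq0$. Using this for the first term of \eqref{N}, and \eqref{cut} with reversal for the second, we get
\begin{align}\label{Pi}
\int f\,d\Pi=\int_{0\to0}(fw)(\ell)\,d\omega+h^2\int_{0\to}\int_{0\to}(fw)(\ell^\omega+\ell^{\omega'})\,d\omega'd\omega.
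\end{align}

\begin{lemma}\label{lem palm}
For every bounded continuous $F$ and every site $y$,
\begin{gather}
\int\av{F(s+\ell)}_\ell\,\Pi(d\ell)=\av{s_0F(s)},\label{P1}\\
\int\ell_y\,\Pi(d\ell)\leq2\av{s_0}G(0,y).\label{P2}
\end{gather}
In particular, the total mass of $\Pi$ is $\av{s_0}$.
\end{lemma}

\begin{proof}
The identity \eqref{P1} follows from \eqref{uu}, \eqref{uubar} and \eqref{Pi}. For \eqref{P2}, take $f=\ell_y$ in \eqref{Pi} and use \eqref{cut} to split off a walk from $0$ to $y$, with local time $\ell$. We integrate over the remaining walks by \eqref{uu} and \eqref{uubar} in the system $\av{\cdot}_\ell$. The first term of \eqref{Pi} contributes $\av{u_y\bar u_0}_\ell-\av{u_yu_0}_\ell$, and the second contributes $2\av{u_yu_0}_\ell$. Thus
\[
\int\ell_y\,\Pi(d\ell)=\int_{0\to y}w(\ell)\big(\av{u_y\bar u_0}_\ell+\av{u_yu_0}_\ell\big)d\omega\leq\int_{0\to y}w(\ell)\av{s_0+s_y}_\ell\,d\omega.
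\]
By \eqref{mono} and Lemma \ref{lem holley}, $\av{s_0+s_y}_\ell\leq2\av{s_0}$.
\end{proof}

\section{Absence of phase coexistence}\label{sec coex}
In this section we fix $\beta$ and $V$, and prove Theorem \ref{thm gibbs}. Let $\Psi_L(t,h)$ be $N^{-1}$ times the logarithm of the partition function on $\T_L$ with potential $V(s)-ts$ and constant real field $h$. It is convex, with partial derivatives $\av{s_0}$ and $2\av{u_0}$. By Lemma \ref{lem A1}, it converges to a limit $\Psi(t,h)$.

Let $D_-\leq D_+$ be the left and right derivatives of $\Psi(\cdot,0)$ at $0$. Let $2m$ be the right derivative of $\Psi(0,\cdot)$ at $0$. Applying Lemma \ref{lem A1}(iii) to a Gibbs state $\nu$ and to its phase rotations gives
\begin{align}\label{tangent}
D_-\leq\nu(s_0)\leq D_+,\qquad|\nu(u_0)|\leq m.
\end{align}
The proof of Lemma \ref{lem plus} exhibits a Gibbs state with $\nu(u_0)=m$, so $m$ is the number in Theorem \ref{thm gibbs}. We will use the fact that almost every ergodic component of a Gibbs state is a Gibbs state \cite[Chapter 14]{ge}.

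\subsection{A dense system and a dilute system}
Let $\varepsilon$ tend to zero along a sequence. Choose $L=L(\varepsilon)\to\infty$ so that $|\Psi_L-\Psi|\leq\varepsilon^2$ at the points $(0,0)$, $(\pm\varepsilon,0)$ and $(0,\varepsilon)$. On $\T_L$, consider the systems
\[
\av{\cdot}^+:\ \text{potential }V(s)-\varepsilon s,\ \text{field }\varepsilon;\qquad\av{\cdot}^-:\ \text{potential }V(s)+\varepsilon s,\ \text{field }0.
\]
We mark the corresponding objects $w$ and $G$ with $\pm$. The system $\av{\cdot}^+$ dominates those with $(t,h)=(\varepsilon,0)$ and $(0,\varepsilon)$. Therefore Lemmas \ref{lem gin} and \ref{lem holley} and the convexity of $\Psi_L$ give
\begin{align}\label{pm}
\av{s_0}^+\geq D_+-2\varepsilon,\qquad\av{u_0}^+\geq m-\varepsilon,\qquad\av{s_0}^-\leq D_-+2\varepsilon.
\end{align}

\begin{lemma}\label{lem plus}
The variable $s_0$ is uniformly integrable under the measures $\av{\cdot}^+$. Along a subsequence of $\varepsilon$,
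\[
\lim_{K\to\infty}\lim_{\varepsilon\to0}\big\langle s_0\,(D_+-[s]_K)_+\big\rangle^+=0,\qquad\lim_{K\to\infty}\lim_{\varepsilon\to0}\,[G^+(0,\cdot)]_K=0.
\]
\end{lemma}

\begin{proof}
Let $\av{\cdot}$ be the system with $t=h=0$. The two relative entropies between $\av{\cdot}^+$ and $\av{\cdot}$ add up to $\varepsilon N(\av{s_0+2\re u_0}^+-\av{s_0})$. This is $O(\varepsilon N)$ by Lemma \ref{lem A1}(i). By Lemma \ref{lem A2}, $s_0$ is uniformly integrable, and a subsequence of $\av{\cdot}^+$ converges to a Gibbs state $\nu^+$.

By \eqref{pm}, $\nu^+(s_0)\geq D_+$ and $\nu^+(u_0)\geq m$. In view of \eqref{tangent}, almost every ergodic component $\nu$ of $\nu^+$ has $\nu(s_0)=D_+$ and $\nu(u_0)=m$. The ergodic theorem gives $[s]_K\to D_+$ almost surely and $[\im u]_K\to0$ in $L^2$ under $\nu^+$. Both claims follow, the second by \eqref{G}.
\end{proof}

\subsection{The mass density has no jump}

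\begin{proposition}\label{prop key}
$D_+=D_-$. Consequently, all Gibbs states have the same mass density.
\end{proposition}

\begin{proof}
Suppose that $\kappa:=D_+-D_->0$. We work along the subsequence of Lemma \ref{lem plus}. The measures $\mathcal N$ and $\Pi$ refer to $\av{\cdot}^+$.

\smallskip
\emph{Step 1. Most walks are surrounded by the dense phase.} Let
\[
\mathcal A:=\Big\{\ell\ \Big|\ [\ell]_K\leq\frac\kappa4,\ \big\langle[s+\ell]_K\big\rangle^+_\ell\geq D_+-\frac\kappa4\Big\}.
\]
By the inequalities of Markov and Jensen, together with Lemma \ref{lem palm},
\[
\Pi(\mathcal A^c)\leq\frac4\kappa\Big(2\av{s_0}^+[G^+(0,\cdot)]_K+\big\langle s_0(D_+-[s]_K)_+\big\rangle^+\Big).
\]
Using Lemma \ref{lem plus}, fix $K$ such that
\begin{align}\label{Ac}
\Pi(\mathcal A^c)\leq\kappa/4
\end{align}
for all small $\varepsilon$. Let $\ell\in\mathcal A$ and $0\leq\lambda\leq1$. By \eqref{mono}, Lemma \ref{lem holley} and \eqref{pm}, for small $\varepsilon$,
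\begin{align}\label{gap}
\big\langle[s]_K\big\rangle^+_{\lambda\ell}-\big\langle[s]_K\big\rangle^-_{\lambda\ell}\geq\big\langle[s]_K\big\rangle^+_{\ell}-\av{s_0}^-\geq\Big(D_+-\frac\kappa2\Big)-(D_-+2\varepsilon)\geq\frac\kappa4.
\end{align}

\smallskip
\emph{Step 2. The difference is felt on the walk itself.} Define
\[
\zeta_x(\ell):=\av{V'(s_x+\ell_x)}^+_\ell-\av{V'(s_x+\ell_x)}^-_\ell.
\]
Since $\av{\cdot}^+_\ell$ dominates $\av{\cdot}^-_\ell$ and $V'$ is increasing, $\zeta_x\geq0$. We claim that there is $c>0$ such that, for all small $\varepsilon$,
\begin{align}\label{claim}
\zeta_0(\lambda\ell)\geq2c\qquad\text{for all }\ell\in\mathcal A,\ 0\leq\lambda\leq1.
\end{align}
Otherwise, there is a sequence of triples $(\varepsilon,\ell,\lambda)$ with $\varepsilon\to0$, $\ell\in\mathcal A$ and $\zeta_0(\lambda\ell)\to0$. Couple the amplitudes $r\geq\tilde r$ of $\av{\cdot}^+_{\lambda\ell}$ and $\av{\cdot}^-_{\lambda\ell}$. The variables $s_x$ are uniformly integrable, because $\av{\cdot}^+$ dominates $\av{\cdot}^+_{\lambda\ell}$. Also, $\lambda\ell_x\leq|B_K|\kappa/4$ for $x\in B_K$.

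Since $V'$ is continuous and strictly increasing, $\zeta_0(\lambda\ell)\to0$ implies $r_0-\tilde r_0\to0$ in probability. Applying Lemma \ref{lem prop} repeatedly, we get $r_x-\tilde r_x\to0$ in probability for all $x\in B_K$. By uniform integrability, the left side of \eqref{gap} tends to zero. This contradiction proves \eqref{claim}.

\smallskip
\emph{Step 3. Most walks weigh exponentially less in the dense system.} Differentiating under the integral sign,
\[
-\frac{d}{d\lambda}\log w^\pm(\lambda\ell)=\sum_x\ell_x\big(\av{V'(s_x+\lambda\ell_x)}^\pm_{\lambda\ell}\mp\varepsilon\big).
\]
Hence
\begin{align}\label{ratio}
w^+(\ell)=w^-(\ell)\,e^{2\varepsilon T-I(\ell)},\qquad I(\ell):=\int_0^1\sum_x\ell_x\,\zeta_x(\lambda\ell)\,d\lambda.
\end{align}
Let $\mathcal B:=\{\ell\mid I(\ell)<cT\}$, which is a translation invariant set. Since $\zeta_x\geq0$, every $\ell\in\mathcal B$ satisfies
\[
\int_0^1\sum_x\ell_x\,1\{\zeta_x(\lambda\ell)<2c\}\,d\lambda\geq\frac T2.
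\]
By the translation invariance of $\mathcal N$, followed by \eqref{claim} and \eqref{Ac},
\begin{align}\label{bad}
\Pi(\mathcal B)=\frac1N\int_{\mathcal B}T\,d\mathcal N\leq2\int_0^1\Pi\big(\zeta_0(\lambda\ell)<2c\big)\,d\lambda\leq2\,\Pi(\mathcal A^c)\leq\frac\kappa2.
\end{align}
If $\varepsilon\leq c/4$, then $w^+\leq e^{-cT/2}w^-$ outside $\mathcal B$, by \eqref{ratio}. We write the contribution of the closed walks to $\Pi$ as in \eqref{Pi}, and use translation invariance for the second term of \eqref{N}. This gives
\begin{align}\label{good}
\Pi(\mathcal B^c)\leq\int_{0\to0}w^-(\ell)\,d\omega+\varepsilon^2\int_{0\to}Te^{-cT/2}w^-(\ell)\,d\omega.
\end{align}

\smallskip
\emph{Step 4. Conclusion.} The dilute system has no field. So by \eqref{uu} and \eqref{uubar},
\[
G^-(0,y)=\av{u_0\bar u_y}^-\leq\av{s_0}^-,
\]
and the first term of \eqref{good} equals $\av{s_0}^-$.

We check that the last integral in \eqref{good} is bounded uniformly in $\varepsilon$. Let $n$ be the number of jumps of the walk, and let $\eta>0$. Convexity gives $w^-(\ell)\leq e^{|V'(0)|T}$. Thus the walks with $T<\eta n$ contribute at most
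\[
C\sum_{n\geq1}(2d\beta)^n\frac{(\eta n)^{n+1}}{(n+1)!}e^{|V'(0)|\eta n},
\]
which is finite if $\eta$ is small. A walk ending at $y$ has $n\geq|y|$, where $|y|$ is the graph distance from the origin. Thus the walks with $T\geq\eta n$ contribute at most $C\sum_ye^{-c\eta|y|/4}G^-(0,y)$, which is also bounded.

The total mass of $\Pi$ is $\av{s_0}^+$. Adding \eqref{bad} and \eqref{good}, we obtain
\[
\av{s_0}^+\leq\av{s_0}^-+\frac\kappa2+O(\varepsilon^2).
\]
By \eqref{pm}, letting $\varepsilon\to0$ gives $\kappa\leq\kappa/2$, a contradiction. The last assertion of the proposition follows from \eqref{tangent}.
\end{proof}

\subsection{Proof of Theorem \ref{thm gibbs}}
By Lemma \ref{lem A2}, the torus measures with $t=h=0$ have limit points, and these are phase invariant Gibbs states. Now let $\nu$ and $\nu'$ be any two Gibbs states.

\smallskip
\emph{Step 1. A common dominating system.} Sample $\xi\sim\nu$ and $\xi'\sim\nu'$ independently. On a cube $\Lambda$ of side $L$, consider the two systems with potential $V$ and fields
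\[
h_x=\beta\sum_{y\sim x,\,y\notin\Lambda}\big(|\xi_y|+|\xi'_y|\big),\qquad\tilde h_x=\beta\sum_{y\sim x,\,y\notin\Lambda}\xi_y.
\]
The first dominates the second, so we can couple their amplitudes with $r\geq\tilde r$. Move the origin to a site chosen uniformly among those at distance at least $\sqrt L$ from $\Lambda^c$. Let $\E$ average over all of this randomness, and let $L\to\infty$.

On any fixed finite set, the averaged law of the second system is $\nu$ for large $L$. For the first system, Lemma \ref{lem A1}(i) shows that $\E V(s_x)$ is bounded for each fixed $x$. So its averaged laws are tight, and $s_x$ is uniformly integrable. The limit points are translation invariant, and they are Gibbs states because the conditional densities depend continuously on the boundary spins.

By Proposition \ref{prop key}, $\E s_x\to\nu(s_0)=\E\tilde s_x$. Hence $r_x-\tilde r_x\to0$ in probability for every fixed $x$. The law of $\tilde r_y$ is fixed and has no atom at $0$. So Lemma \ref{lem prop} gives
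\begin{align}\label{edge}
\chi_r(k_{xy})-\re\tilde\chi_{\tilde r}(k_{xy})\to0\quad\text{in probability, for every edge }xy.
\end{align}

\smallskip
\emph{Step 2. Phase invariant observables.} For each fixed neutral $k$, the variables $1/\chi_r(k)$ are tight, by \eqref{pos} and $r\geq\tilde r$. Thus \eqref{gin2} and \eqref{edge} show that the ratio $\tilde\chi_{\tilde r}(k)/\chi_r(k)$ changes by $o(1)$ in probability when some $k_{xy}$ is added to $k$. The ratio equals $1$ at $k=0$, and every neutral $k$ is a finite sum of vectors $k_{xy}$. Hence $\chi_r(k)-\tilde\chi_{\tilde r}(k)\to0$ in probability. For every bounded Lipschitz local function $f$, it follows that
\[
\nu\big(f(r)e^{ik\cdot\theta}\big)=\lim_{L\to\infty}\E\big[f(r)\chi_r(k)\big].
\]
The right side is symmetric in $\nu$ and $\nu'$. These observables determine the average of a measure over phase rotations. So $\nu$ and $\nu'$ have the same phase average, which proves the first assertion of the theorem.

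If $\nu$ is ergodic, the ergodic decomposition of its phase average is carried by the rotations of $\nu$. By the uniqueness of the ergodic decomposition, any two ergodic Gibbs states are rotations of each other. In the proof of Lemma \ref{lem plus} we found one with $\nu(u_0)=m$. This proves (ii).

\smallskip
\emph{Step 3. The case $m=0$.} Let $\av{\cdot}$ be the first system of Step 1. Then $\av{u_0}\geq0$, and $\E\av{u_0}\to0$ by \eqref{tangent}. For $n\geq1$, \eqref{mono} and Lemmas \ref{lem gin} and \ref{lem holley} give $\av{u_0^{n-1}}_\ell\leq\av{u_0^{n-1}}$. Taking $Q=u_0^{n-1}$ in \eqref{bfs}, we get $\av{u_0^n}\leq\av{u_0}\av{u_0^{n-1}}$. Therefore
\[
0\leq\av{r_0^n\chi_r(n\mathbf 1_0)}=\av{u_0^n}\leq\av{u_0}^n,
\]
and so $\chi_r(n\mathbf 1_0)\to0$ in probability. By \eqref{gin3}, $\chi_r(k+n\mathbf 1_0)\to0$ in probability for every neutral $k$. By \eqref{gin1}, the same holds for $\tilde\chi_{\tilde r}$. Together with complex conjugation, this gives $\nu(f(r)e^{il\cdot\theta})=0$ whenever $l$ is not neutral. So every Gibbs state is phase invariant, and (i) follows.\qed

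\section{Equivalence of ensembles and localization}\label{sec micro}
We return to the DNLS. For $\beta>0$ and $\mu\in\R$, let $\nu_{\beta,\mu}$ be the phase invariant Gibbs state of Theorem \ref{thm gibbs}. Let $\QQ_L^{\beta,\mu}$ be the probability measure on $\C^{\T_L}$ proportional to $e^{-\beta H+\mu M}du$, and set
\[
P_L(\beta,\mu):=\frac1N\log\int e^{-\beta H+\mu M}du.
\]
By Lemma \ref{lem A1}(ii), these convex functions converge to a finite limit $P$. We write $H=\sum_x\mathfrak h(\tau_xu)$, where $\mathfrak h(u)=\sum_{i=1}^d|u_{e_i}-u_0|^2+s_0^q/q$.

\subsection{Choice of the temperature and the chemical potential}

\begin{proposition}\label{prop C1}
The function $P$ is $C^1$ on $(0,\infty)\times\R$, with
\[
\partial_\mu P=\nu_{\beta,\mu}(s_0),\qquad\partial_\beta P=-\nu_{\beta,\mu}(\mathfrak h).
\]
Moreover, $\QQ^{\beta,\mu}_L(u_x\bar u_y)\to\nu_{\beta,\mu}(u_x\bar u_y)$, and the limit is continuous in $(\beta,\mu)$.
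\end{proposition}

\begin{proof}
Let $z_L\to z=(\beta,\mu)$ along any sequence $L\to\infty$. By convexity, the gradients of $P_L$ are bounded near $z$. Hence
\[
\Ent(\QQ_L^{z_L}|\QQ_L^z)\leq N(z_L-z)\cdot\big(\nabla P_L(z_L)-\nabla P_L(z)\big)=o(N).
\]
By Lemma \ref{lem A2} and Theorem \ref{thm gibbs}, $\QQ_L^{z_L}\to\nu_z$, together with the expectations of $u_x\bar u_y$. Rescaling the variable $u_0$ in its conditional density gives the identity
\[
\av{s_0V'(s_0)}=1+\beta\sum_{y\sim0}\re\av{u_0\bar u_y},
\]
both on the torus and in a Gibbs state. By \eqref{Vdnls}, it shows that the expectations of $s_0^q$ converge as well. Therefore $\nabla P_L(z_L)\to(-\nu_z(\mathfrak h),\nu_z(s_0))$.

By the mean value theorem, the one-sided derivative of $P$ at $z$ in any direction $v$ is the limit of $\nabla P_L(z_L)\cdot v$ for some $z_L\to z$. So $P$ is differentiable with the stated gradient. Being convex, it is $C^1$. The continuity of $\nu_z(u_x\bar u_y)$ follows from the convergence along all sequences $z_L\to z$, by a diagonal argument.
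\end{proof}

\begin{proposition}\label{prop onto}
If $g_1(a)<E<g_2(a)$, there are $\beta>0$ and $\mu\in\R$ with $\nu_{\beta,\mu}(s_0)=a$ and $\nu_{\beta,\mu}(\mathfrak h)=E$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop C1}, it suffices to show that $f(\beta,\mu):=P(\beta,\mu)+\beta E-\mu a$ attains its infimum on $(0,\infty)\times\R$. Let $\rho$ be an i.i.d.\ law whose one-site marginal has finite moments and finite differential entropy $S(\rho)$. Jensen's inequality gives
\begin{align}\label{trial}
f(\beta,\mu)\geq S(\rho)+\beta\big(E-\rho(\mathfrak h)\big)+\mu\big(\rho(s_0)-a\big).
\end{align}
Choose $0<\eta<a$ with $g_1(a+\eta)<E-\eta$. Uniform distributions on small discs provide laws with $\rho(s_0)=a\pm\eta$ and $\rho(\mathfrak h)\leq E-\eta$. Thus $f\geq\eta(\beta+|\mu|)-C$. Taking $\rho=\gamma_a$ in \eqref{trial} gives
\begin{align}\label{low}
f(\beta,\mu)\geq\log(\pi ea)-\beta\big(g_2(a)-E\big).
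\end{align}
On the other hand, for even $L$, the terms of $H$ split into $2^d$ classes, each consisting of independent variables under $\gamma_a$. By H\"older's inequality,
\[
f(\beta,-1/a)\leq\log(\pi ea)+\beta E+2^{-d}\log\gamma_a\big(e^{-2^d\beta\mathfrak h}\big)=\log(\pi ea)-\beta\big(g_2(a)-E\big)+O(\beta^2).
\]
So $\inf f<\log(\pi ea)$. A minimizing sequence is bounded, and by \eqref{low} it stays away from $\beta=0$.
\end{proof}

\subsection{Proofs of Theorems \ref{thm main}, \ref{thm loc} and \ref{thm cont}}

\begin{proof}[Proof of Theorem \ref{thm main}]
\emph{Step 1. A reference measure.} We consider two situations. In the first, $(a,E)$ are the mass and energy densities of some $\nu_{\beta,\mu}$, and we set $\nu^*=\nu_{\beta,\mu}$ and $\QQ_L=\QQ_L^{\beta,\mu}$. In the second, $E\geq g_2(a)$, and we set $\nu^*=\gamma_a$, $(\beta,\mu)=(0,-1/a)$, and let $\QQ_L$ be the corresponding Gaussian measure on the torus. By Proposition \ref{prop onto}, at least one situation occurs. In both, for every $\delta>0$,
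\begin{align}\label{shellprob}
\lim_{L\to\infty}\frac1N\log\QQ_L(C_L^\delta)=0.
\end{align}
In the first situation, the differentiability of $P$ and Chernoff's bound give $\QQ_L(C^\delta_L)\to1$. In the second, require that $s_0^q/(qN)$ lie between $E-g_2(a)$ and $E-g_2(a)+\delta/2$. For large $L$, this has probability at least $e^{-CN^{1/q}}$. On this event, the origin changes the mass and the gradient energy by $o(N)$ with probability tending to one. The law of large numbers for the other sites then gives \eqref{shellprob}.

\smallskip
\emph{Step 2. Convergence.} Let $\delta_j\to0$, and let $L_j\to\infty$ be so large that $\QQ_{L_j}(C^{\delta_j}_{L_j})\geq e^{-\delta_jN}$. Let $A_j\subset C^{\delta_j}_{L_j}$ be translation and phase invariant sets with $\PP^{\delta_j}_{L_j}(A_j)\geq e^{-o(N)}$, and let $\pi_j$ be the uniform distribution on $A_j$. On $C^\delta_L$, the density of $\QQ_L$ varies by a factor of at most $e^{2(\beta+|\mu|)\delta N}$. Hence $\Ent(\pi_j|\QQ_{L_j})=o(N)$. By Lemma \ref{lem A2} and Theorem \ref{thm gibbs},
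\begin{align}\label{pij}
\pi_j\to\nu^*.
\end{align}
If \eqref{conv} failed, we could contradict \eqref{pij} with $A_j=C^{\delta_j}_{L_j}$. Suppose that \eqref{conc} failed for a real function $F$. After possibly changing the sign of $F$, we could take for $A_j$ the set on which the spatial average of $F$ exceeds $\nu^*(F)+\epsilon$. Then $\pi_j(F)\geq\nu^*(F)+\epsilon$, which again contradicts \eqref{pij}.

\smallskip
\emph{Step 3. The parametrization.} The conditional law of $u_0$ determines $(\beta,\mu)$. So the measures $\nu_{\beta,\mu}$ are distinct, and none of them is a measure $\gamma_a$. The densities $(a,E)$ of $\nu_{\beta,\mu}$ are admissible by Jensen's inequality. By Step 2, they determine $\nu_{\beta,\mu}$ as the limit in \eqref{conv}. Therefore the map $(\beta,\mu)\mapsto(a,E)$ is injective, and its values satisfy $E<g_2(a)$. It is continuous by Proposition \ref{prop C1}, and its image is the whole region $g_1(a)<E<g_2(a)$ by Proposition \ref{prop onto}. By invariance of domain, it is a homeomorphism.
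\end{proof}

\begin{proof}[Proof of Theorem \ref{thm loc}]
Let $\mathfrak h_R=\sum_i\min(|u_{e_i}-u_0|^2,R)+\min(s_0^q,R)/q$. For $\delta\leq1$, we have $\sum_xs_x^q\leq q(E+1)N$ on $C^\delta_L$. Also, $(|u_x-u_y|^2-R)_+\leq CR^{1-q}(s_x^q+s_y^q)$. Hence, on $C_L^\delta$,
\[
\Big|X_R+\frac1N\sum_x\mathfrak h_R(\tau_xu)-E\Big|\leq\delta+CR^{1-q}.
\]
As $R\to\infty$, $\nu^*(\mathfrak h_R)$ increases to $\nu^*(\mathfrak h)=\min(E,g_2(a))$. Applying \eqref{conc} to $\mathfrak h_R$ gives \eqref{loc}. The last assertion follows from $qNX_R\geq\max_x|u_x|^{2q}-R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm cont}]
For $\xi\in(2\pi/L)\T_L$, let $\hat u(\xi)=N^{-1/2}\sum_xe^{i\xi\cdot x}u_x$ and $\sigma(\xi)=2\sum_i(1-\cos\xi_i)$. The infrared bound \cite{fss} states that, for even $L$ and $\xi\neq0$,
\[
\QQ^{\beta,\mu}_L\big(|\hat u(\xi)|^2\big)\leq\frac1{\beta\sigma(\xi)}.
\]
By Proposition \ref{prop C1}, the spectral measure of $u$ under $\nu_{\beta,\mu}$ therefore consists of an atom at $0$ and a density at most $1/(\beta\sigma)$ with respect to $d\xi/(2\pi)^d$. The mass of the atom is $\lim_K\nu_{\beta,\mu}(|[u]_K|^2)$. By Theorem \ref{thm gibbs} and the ergodic theorem, this equals $m^2$. Thus
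\begin{align}\label{ir}
0\leq\nu_{\beta,\mu}\big(|[u]_K|^2\big)-m^2\leq\frac1\beta\int_{[-\pi,\pi]^d}\Big|\frac1{|B_K|}\sum_{x\in B_K}e^{i\xi\cdot x}\Big|^2\frac{d\xi}{(2\pi)^d\sigma(\xi)}.
\end{align}
For $d\geq3$ the function $1/\sigma$ is integrable, so the integral tends to zero as $K\to\infty$. Hence $m^2$ is the locally uniform limit of the functions $\nu_{\beta,\mu}(|[u]_K|^2)$. These are continuous by Proposition \ref{prop C1}.
\end{proof}

\section{Examples}\label{sec ex}

\subsection{The cubic equation}
For $p=3$, we have $g_1(a)=a^2/2$ and $g_2(a)=2da+a^2$. For $d=1$, subtracting $2M$ from $H$ gives the ground state line $a^2/2-2a$ and the infinite temperature line $a^2$ of \cite{rckg}. Theorems \ref{thm main} and \ref{thm loc} establish the phase diagram bounded by these two lines, and its analogue in every dimension.

\subsection{Condensation in dimensions three and higher}
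Let $d\geq3$, $p>1$ and $\beta>0$. If $\mu<0$, then \eqref{Vdnls} gives $w(\ell)\leq e^{-(2d\beta-\mu)T}$. In a constant field $h>0$, \eqref{bfs} yields
\[
\av{u_0}\leq h\sum_{n\geq0}\frac{(2d\beta)^n}{(2d\beta-\mu)^{n+1}}=\frac h{|\mu|},
\]
so $m=0$. On the other hand, \eqref{ir} with $K=0$ gives $m^2\geq a-C_d/\beta$. By \eqref{trial}, $P$ grows superlinearly in $\mu$, so $a=\partial_\mu P\to\infty$ as $\mu\to\infty$. Hence $m>0$ for large $\mu$.

The microcanonical ensemble thus has three regimes: a condensed one, a normal one, and a localized one. The condensate density vanishes on the boundary between the first two.

\appendix
\section{Auxiliary lemmas}
The facts below are standard (see \cite{ge,lp}). We prove them in the form used above. Throughout, $\beta>0$ and $V$ satisfies Assumption \ref{ass}. Since $V$ is bounded below and superlinear, a uniform bound on the expectation of $V(s_x)$ implies the uniform integrability of $s_x$.

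\begin{lemma}\label{lem A1}
Let $|t|\leq1$, and consider systems with potential $V(s)-ts$.\\
(i) For arbitrary fields, and with the coupling $\beta$ on each edge replaced by any number in $[0,\beta]$,
\[
\frac12\sum_x\av{V(s_x)}\leq\log\Big\langle\exp\Big(\frac12\sum_xV(s_x)\Big)\Big\rangle\leq C|\Lambda|+\sum_x|h_x|^2.
\]
(ii) Let $Z_\Lambda(t,h)$ be the partition function in a constant field $h\in[-1,1]$. Then $|\Lambda|^{-1}\log Z_\Lambda(t,h)$ converges to the same finite limit $\Psi(t,h)$ along cubes and along tori.\\
(iii) Every Gibbs state $\nu$ for $(\beta,V)$ satisfies $t\nu(s_0)+2h\re\nu(u_0)\leq\Psi(t,h)-\Psi(0,0)$.
\end{lemma}

\begin{proof}
(i) The first inequality is Jensen's. The exponential moment is a ratio of two partition functions. In the numerator, use $u_x\bar u_y+\bar u_xu_y\leq s_x+s_y$ and $\bar h_xu_x+h_x\bar u_x\leq|h_x|^2+s_x$. The denominator is at least $(\int e^{-V(|u|^2)-|u|^2}du)^{|\Lambda|}$, by Jensen's inequality in the phases.

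(ii) Decrease the couplings on a set $B$ of edges linearly to zero. By (i), for every $R$, this changes $\log Z_\Lambda$ by at most $2\beta R|B|+\eta(R)|\Lambda|$, where $\eta(R)\to0$ as $R\to\infty$. In this way, cut a cube or torus of side $L$ into cubes $\Lambda_l$ of side $l$ and $O(lL^{d-1})$ isolated sites. We obtain
\[
\limsup_{L\to\infty}\Big|\frac{\log Z_\Lambda}{|\Lambda|}-\frac{\log Z_{\Lambda_l}}{|\Lambda_l|}\Big|\leq\frac{CR}l+\eta(R).
\]
Let $l\to\infty$, and then $R\to\infty$.

(iii) Let $\av{\cdot}_\Lambda$ be the system on a cube $\Lambda$ with $t=h=0$. Under $\nu$, the conditional law in $\Lambda$ has density $e^U/\av{e^U}_\Lambda$ with respect to $\av{\cdot}_\Lambda$, where $U$ is the interaction across the boundary. By phase invariance, $\av U_\Lambda=0$, so $\av{e^U}_\Lambda\geq1$. By the convexity of the relative entropy, the marginal $\nu_\Lambda$ satisfies $\Ent(\nu_\Lambda|\av{\cdot}_\Lambda)\leq\nu(U)=o(|\Lambda|)$. The entropy inequality gives
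\[
|\Lambda|\big(t\nu(s_0)+2h\re\nu(u_0)\big)\leq o(|\Lambda|)+\log Z_\Lambda(t,h)-\log Z_\Lambda(0,0).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem A2}
Let $\QQ_L$ be the system on $\T_L$ with potential $V$ and no field. Let $\pi_L$ be translation invariant probability measures on $\C^{\T_L}$ with $\Ent(\pi_L|\QQ_L)=o(N)$ along a sequence $L\to\infty$. Then the sequence $\pi_L$ is tight, $s_0$ is uniformly integrable, and every limit point is a Gibbs state. If instead $\QQ_L$ is the product measure with the one-site marginal of $\gamma_a$, then $\pi_L\to\gamma_a$.
\end{lemma}

\begin{proof}
By the entropy inequality and Lemma \ref{lem A1}(i), $\pi_L(V(s_0))$ is bounded. This gives tightness and uniform integrability. In the Gaussian case, the same argument with $s/a$ in place of $V(s)$ gives tightness.

Fix a finite set $\Lambda$, and let $\mathcal K$ be the Markov kernel that resamples the spins in $\Lambda$ from their conditional law under $\QQ_L$. For large $L$, it does not depend on $L$. Let $F$ be a bounded continuous function of the spins in a cube $B$ that contains $\Lambda$ and its neighbors. Then $\mathcal KF$ is a function of the same kind.

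The torus contains $n\geq cN$ disjoint translates of $B$. Under $\QQ_L$, the spins in the corresponding translates of $\Lambda$ are independent given all the other spins. The chain rule and the convexity of the relative entropy, together with translation invariance, give
\[
n\,\Ent\big(\pi_{L,B}\,\big|\,\pi_{L,B}\mathcal K\big)\leq\Ent(\pi_L|\QQ_L),
\]
where $\pi_{L,B}$ is the marginal on $B$. By Pinsker's inequality, $\pi_L(F-\mathcal KF)\to0$. So every limit point is invariant under all the kernels $\mathcal K$. It is therefore a Gibbs state in the first case, and equals $\gamma_a$ in the second.
\end{proof}

\end{document}
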